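\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\bA}{{\bf A}}\newcommand{\bG}{{\bf G}}\newcommand{\bH}{{\bf H}}
\newcommand{\bI}{{\bf I}}\newcommand{\bL}{{\bf L}}\newcommand{\bM}{{\bf M}}
\newcommand{\bP}{{\bf P}}\newcommand{\bR}{{\bf R}}\newcommand{\bS}{{\bf S}}
\newcommand{\bT}{{\bf T}}\newcommand{\bX}{{\bf X}}\newcommand{\bY}{{\bf Y}}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fii}{\mathfrak i}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fz}{\mathfrak z}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Int}{\operatorname{Int}}\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{{\rm GL}}\newcommand{\SL}{{\rm SL}}\newcommand{\Spin}{{\rm Spin}}

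\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Multiplicities of Distinguished Representations and\\ the Gelfand Property of $p$-adic Symmetric Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To each maximal $\theta$-split torus of a $p$-adic symmetric space we attach an irreducible unitary representation whose multiplicity is at least an explicit index. It follows that every symmetric Gelfand pair is stable. We prove the converse for all pairs with no factor of type CII or DIII, and we list the symmetric Gelfand pairs of the exceptional groups. There is no restriction on $p$.
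\end{abstract}

\tableofcontents
\parskip=.1in

\section{Introduction}

Our aim is to decide which symmetric spaces over a $p$-adic field have multiplicity one.

The first result (Theorem \ref{lower}) is an inequality
$$\langle \Omega,\pi\rangle_G\ \ge\ \#\big((A\cap\Omega)/s(M)\big),$$
in which:
\begin{itemize}
\item $F$ is any finite extension of $\mathbb Q_p$, with $p=2$ allowed, and $\bG$ is a connected reductive $F$-group. We write $G=\bG(F)$, and likewise for other varieties.
\item $\theta$ is an $F$-involution of $\bG$ with fixed group $\bH$, and $s(g)=g\theta(g)^{-1}$. Thus $\bX=s(\bG)$ is a copy of $\bG/\bH$.
\item $\Omega$ is a $G$-orbit in $X$, and $\langle\Omega,\pi\rangle_G=\dim\Hom_G(\pi,C^\infty(\Omega))$. For $\Omega=s(G)$ this number is $\dim\Hom_H(\pi,1)$.
\item $\bA$ is any maximal $\theta$-split torus that is defined over $F$, and $\bM$ is its centralizer. The set $s(M)$ is a subgroup of finite index in $A$.
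\item $\pi$ is a suitable irreducible unitary representation of $G$. It depends on $\bA$ but not on $\Omega$.
\end{itemize}

Put $\sigma(g)=\theta(g)^{-1}$. The pair $(G,H)$ is called \emph{stable} \cite{C}, or \emph{good} \cite{AG}, if $\sigma$ preserves every closed double coset $HgH$. Consider the conditions:
\begin{itemize}
\item[(1)] $(G,H)$ is a \emph{Gelfand pair}, by which we mean that $\dim\Hom_H(\pi,1)\le1$ for every irreducible unitary $\pi$.
\item[(2)] $\dim\Hom_H(\pi,1)\cdot\dim\Hom_H(\tilde\pi,1)\le1$ for every irreducible smooth $\pi$.
\item[(3)] Every bi-$H$-invariant distribution on $G$ is fixed by $\sigma$.
\item[(4)] $(G,H)$ is stable.
\item[(5)] $A\cap s(G)=s(M)$ for every maximal $\theta$-split torus $\bA$ defined over $F$.
\end{itemize}
The main theorem (Theorem \ref{main}) says that (1) always implies (4). It also says that all five conditions are equivalent when no simple factor of the pair is, over $\overline F$, of one of the types
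$${\rm CII}:\ (\mathfrak{sp}_{2a+2b},\,\mathfrak{sp}_{2a}\oplus\mathfrak{sp}_{2b}),\ \ a,b\ge1,
\qquad {\rm DIII}:\ (\mathfrak{so}_{2a},\,\mathfrak{gl}_a),\ \ a\ge4 .$$
Outside these two families, therefore, multiplicity one is decided by a finite computation with tori, and the Gelfand--Kazhdan method succeeds whenever multiplicity one is true. For example, if $\bG$ is absolutely almost simple of exceptional type, then $(G,H)$ is a Gelfand pair exactly when its type is FII, EIII or EIV, or its type is EVII and $\bG$ is adjoint (Corollary \ref{exceptional}).

We make no claim that (4) implies (1) in types CII and DIII. Note also that, for a non-unitary $\pi$, condition (2) bounds the multiplicity only when $\tilde\pi$ is distinguished too.

Here is the idea behind the inequality. Suppose $A$ is compact modulo the center. We consider functions on $X$ that oscillate with a very high frequency, given by a generic element of ${\rm Lie}(\bA)$. Such functions are concentrated near $A$. Those concentrated near different cosets of $s(M)$ generate orthogonal representations. On the other hand, integration over closed orbits carries one irreducible representation from the trivial coset to every other coset, and Fourier inversion shows that the result is nonzero. Parabolic induction then handles a general torus.

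For the implication from (5) to (3), we first use (5) to exclude a list of simple factors. For the remaining factors, descent reduces the question to distributions on the nilpotent cone. These are controlled either by homogeneity or by an argument with odd powers.

Hakim \cite{H2} computes the multiplicities of regular supercuspidal representations (see also Zhang \cite{Z}). He raises the question of a result about the whole space $X$, modelled on his theorem \cite{H1} that a tame supercuspidal representation has multiplicity $0$ or $4$ on $\GL_n/{\rm O}_n$ for odd $p$. The right side of our inequality, summed over $\Omega$, is $[A:s(M)]$. In that example one may take $A=E^\times$ for a field $E$ of degree $n$, and the index is $[E^\times:E^{\times2}]=4$. We do not use the formula of \cite{H2}, because it excludes small primes and wildly ramified tori, while (5) involves all tori.

The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are the Gelfand--Kazhdan criterion. Classical instances of multiplicity one appear in \cite{Fl,HR,JR}. Aizenbud and Gourevitch \cite{AG} deduced $(4)\Rightarrow(3)$ from a conjectural regularity property, which Aizenbud \cite{A} proved for Sekiguchi's nice pairs. Over $\mathbb C$, regularity was recently proved by Li, Xiao and Yu \cite{LXY} and by Ge \cite{Ge}, following Rubio \cite{Ru}. In the other direction, Carmeli \cite{C} showed that the Gelfand property forces $H$ to have a single open orbit on each flag variety of $G$. As he observes, over a $p$-adic field this is strictly weaker than stability.

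Section 3 follows the method of \cite{AG} and \cite{A}, and the treatment of one simple factor at a time has a counterpart in \cite{LXY,Ge}. The vectors of prescribed frequency in Section 2 come from Howe's orbit method \cite{Ho}, and their use for periods is in the spirit of Nelson and Venkatesh \cite{NV}.

\section{Representations with Large Multiplicity}

\subsection{Background}

All representations are smooth and complex, and ``unitary'' means that there is an invariant inner product. We allow $\theta=1$. The group $\bG$ acts on $\bX$ by $g*y=gy\theta(g)^{-1}$. There are finitely many $G$-orbits in $X$, and they are open. The stabilizer $\bH_y$ of $y\in X$ is the fixed group of the involution $\theta_y=\Int(y)\circ\theta$, and
$$\theta_{g*y}=\Int(g)\circ\theta_y\circ\Int(g)^{-1}.$$
Write $\fg=\fh_y\oplus\fp_y$ for the decomposition into the $1$ and $-1$ eigenspaces of $\theta_y$. We omit $y$ when $y=1$. Fix a nondegenerate symmetric form $\langle\ ,\ \rangle$ on $\fg$ that is invariant under $\bG$ and $\theta$. Then $\fp_y=\fh_y^\perp$.

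A torus is \emph{$\theta$-split} if $\theta$ acts on it by inversion. Maximality always refers to $\overline F$. Maximal $\theta$-split tori defined over $F$ exist, since a generic element of $\fp$ determines one. Given such a torus $\bA$, put $\bM=Z_\bG(\bA)$ and $\bI=\bM\cap\bH$. Call $a\in\bA$ \emph{regular} if $Z_\bG(a)=\bM$.

\begin{fact}[\cite{KR,Ri}]\label{structure}
The following hold over $\overline F$.
\begin{itemize}
\item[(a)] The maximal $\theta$-split tori are conjugate under $\bH^\circ$. Moreover $\bM=\bA\bI$, $\bH=\bH^\circ\bI$ and $N_\bG(\bA)=\bM N_\bH(\bA)$.
\item[(b)] An element of $\bX$ (resp.\ $\fp$) has a closed $\bH$-orbit if and only if it is semisimple, if and only if it is $\bH$-conjugate into $\bA$ (resp.\ $\fa$).
\item[(c)] Conjugation $\bH/\bI\times\bA_{\rm reg}\to\bX$ is a finite \'etale covering of the inverse image of an open subset of $\bX/\!/\bH$. The inverse image of $\bA$ under this covering is $N_\bH(\bA)/\bI\times\bA_{\rm reg}$.
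\end{itemize}
\end{fact}

By (a), $s:\bM\to\bA$ is a surjective homomorphism with kernel $\bI$, and $m*a=s(m)a$. So the $M$-orbits in $A$ are the cosets of the open subgroup $s(M)$. There are finitely many of them, since $H^1(F,\bI)$ is finite. For $b\in A$, the torus $\bA$ is also maximal $\theta_b$-split, and $\bM\cap\bH_b=\bI$.

\subsection{Functions with a prescribed frequency}\label{sec:freq}

In this subsection and the next, assume that the maximal $F$-split subtorus $\bA_0$ of $\bA$ is central in $\bG$. Let $\varpi$ be a uniformizer and let $\Gamma\subset A_0$ be the group of values at $\varpi$ of the cocharacters of $\bA_0$. Then $\Gamma$ acts freely and properly on $X$, and $A$ is compact modulo this action. The map $A\to(\bG/\bG_{\rm der})(F)$ is proper.

Fix $\xi\in\fa$ with $Z_\bG(\xi)=\bM$. We also require that $\xi$ lie in none of the finitely many subspaces $\Ad(g)\fa\ne\fa$ with $g\in N_\bG(\bM)(\overline F)$.

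Fix a lattice $\Lambda\subset\fg$, and put $\Lambda_r=\varpi^r\Lambda$ and $K_r=\exp\Lambda_r$ for large $r$. From now on $n$ is a sufficiently large integer. The letter $C$ denotes constants independent of $n$, and $O(r)$ denotes an element of $\Lambda_{r-C}$. The Campbell--Hausdorff formula shows that $K_r$ is a group and that, for $Z,Z'\in\Lambda_r$ and $r'\ge r$,
\begin{gather*}
\log(e^Ze^{Z'})=Z+Z'+O(2r),\qquad \exp(Z+\Lambda_{r'})=K_{r'}e^Z,\\
\log(e^Ze^{Z'}e^{-Z}e^{-Z'})=[Z,Z']+O(3r).
\end{gather*}
Also, $\exp$ maps $\fh_y\cap\Lambda_r$ onto $H_y\cap K_r$ and respects Haar measures.

Let $\psi$ be a nontrivial character of $F$, and put
$$\lambda(Z)=\psi\big(\varpi^{-5n}\langle\xi,Z\rangle\big).$$
Then $\phi(e^Z)=\lambda(Z)$ is a character of $K_{3n}$. For $a\in A$ it is trivial on $H_a\cap K_{3n}$, because $\xi\in\fp_a$.

\begin{definition}
For $3n\le r\le4n$, let $V_r$ be the space of all functions $f$ on $X$ such that $f(\gamma k*y)=\phi(k)f(y)$ for all $\gamma\in\Gamma$, $k\in K_r$ and $y\in X$.
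\end{definition}

\begin{lemma}\label{support}
Every $f\in V_r$ is supported in $K_{5n-r-C}*A$.
\end{lemma}

\begin{proof}
Suppose $f(y)\ne0$. Then $\lambda$ is trivial on $\fh_y\cap\Lambda_r$. By Pontryagin duality, $\fp_y$ contains an element $\eta=\xi+O(5n-r)$, where the constant does not depend on $y$. The map $(k,\zeta)\mapsto\Ad(k)\zeta$ from $G\times\fm$ to $\fg$ is a submersion at $(1,\xi)$. Hence $\eta=\Ad(k)\zeta$, with $k\in K_{5n-r-C}$ and $\zeta=\xi+O(n)$ in $\fm$. Put $y'=k^{-1}*y$, so that $\zeta\in\fp_{y'}$. We show that $y'\in A$.

The semisimple part $\zeta_s$ lies in $\fp_{y'}$. Its centralizer lies in $\fm$, since $\ad\zeta$ is invertible on $\fg/\fm$. By Fact \ref{structure}(b), we can write $y'=s(g)$ with $g\in\bG(\overline F)$ and $\zeta_s\in\Ad(g)\fa$. Then $\Ad(g)\fm$ centralizes $\zeta_s$. So $g$ normalizes $\bM$, and $\zeta_s$ is central in $\fm$. It follows that $\zeta_s$ is the projection of $\zeta$ to the center of $\fm$, whence $\zeta_s=\xi+O(n)$. Our choice of $\xi$ now forces $\Ad(g)\fa=\fa$. Therefore $g\in\bM\bH$ and $y'\in s(\bM)=\bA$.
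\end{proof}

Thus $V_{4n}$ is a finite-dimensional subspace of $C_c^\infty(\Gamma\backslash X)$. The sets $K_{n-C}*c$, for $c\in A/s(M)$, are disjoint when $n$ is large. Accordingly $V_{4n}=\bigoplus_cV^c$, where $V^c$ consists of the functions supported in $K_{n-C}*c$. Let $W^c$ be the span of the $G$-translates of $V^c$, and let $W=\sum_cW^c$.

\begin{lemma}\label{orth}
The spaces $W^c$ are mutually orthogonal in $L^2(\Gamma\backslash X)$.
\end{lemma}

\begin{proof}
Fix $a\in c$ and $a'\in c'$, independently of $n$. Suppose $f\in V^c$, $f'\in V^{c'}$ and $g\in G$ are such that $gf$ is not orthogonal to $f'$. Then $K_{4n}\cap gK_{4n}g^{-1}$ acts on $gf$ and $f'$ by the same character. So $\lambda$ and $\lambda\circ\Ad(g)^{-1}$ agree on $\Lambda_{4n}\cap\Ad(g)\Lambda_{4n}$. By duality,
\begin{equation}\label{intertwine}
\Ad(g)\eta=\eta'\quad\text{for some }\eta=\xi+O(n)\text{ and }\eta'=\xi+O(n).
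\end{equation}
The supports of $gf$ and $f'$ also meet. Multiply $g$ on each side by suitable elements of $K_{n-C}$, of $\Gamma$, and of a fixed compact subset of $M$. This preserves \eqref{intertwine} and lets us assume $g*a=a'$.

Now $\Ad(g)$ carries $\theta_a$ to $\theta_{a'}$. We may therefore replace $\eta$ and $\eta'$ by their components in $\fp_a$ and $\fp_{a'}$. The maps $H_a\times\fa\to\fp_a$ and $H_{a'}\times\fa\to\fp_{a'}$ are submersions at $(1,\xi)$. After changing $g$ within $H_{a'}gH_a$, we may thus assume $\eta,\eta'\in\fa$. Both elements then have centralizer $\bM$, so $g$ normalizes $\bM$. The finite group $N_\bG(\bM)/\bM$ acts on the center of $\fm$, and $\xi$ has trivial stabilizer. Since $\eta$ and $\eta'$ are close to $\xi$, we get $g\in M$. Hence $a'=s(g)a$ and $c=c'$.
\end{proof}

\begin{lemma}\label{tau}
There is an irreducible subrepresentation $\tau\subset W$ containing a function $f\in V_{3n}$ with $f(1)\ne0$.
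\end{lemma}

\begin{proof}
A subrepresentation of $W$ that meets $V_{4n}$ trivially is orthogonal to $V_{4n}$, hence to $W$, and so it is zero. Among the nonzero subrepresentations, take one whose intersection with $V_{4n}$ has least dimension. That intersection generates an irreducible representation. Being admissible, this has an orthogonal complement in $W$. Repeating the argument, we see that $W$ is a finite direct sum of irreducible representations.

The function that equals $\phi(k)$ at $\gamma k*1$, for $\gamma\in\Gamma$ and $k\in K_{3n}$, and that vanishes elsewhere, is well defined and lies in $V_{3n}$. Its irreducible components lie in $V_{3n}$, and one of them is nonzero at $1$.
\end{proof}

\subsection{Passing from one coset to another}

\begin{proposition}\label{transfer}
The representation $\tau$ embeds in $W^c$ for every $c\in A/s(M)$.
\end{proposition}

\begin{proof}
Fix a regular element $b\in c$, independently of $n$. For $h\in H_b$ we have $h*y=h(yb^{-1})h^{-1}b$. Apply Fact \ref{structure}(c) to $\theta_b$. If $N$ is a small compact open neighborhood of $1$ in $A$, it shows that
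\begin{equation}\label{cover}
H_b/I\times N\to X,\qquad(h,y)\mapsto h*y,
\end{equation}
is a proper local isomorphism, and that the inverse image of $A$ is $N_{H_b}(\bA)/I\times N$. The points $h*y$ and $y$ have the same image in $\bG/\bG_{\rm der}$, so \eqref{cover} remains proper as a map to $\Gamma\backslash X$. Hence
$$\ell(v)=\int_{\fa\cap\Lambda_{4n}}\overline{\lambda(Z)}\int_{H_b/I}v(he^Z*1)\,dh\,dZ$$
defines an $H_b$-invariant linear form on $\tau$. We construct a vector on which it is nonzero.

The pairing $\langle\xi,[Z,Z']\rangle$ on $\fh\times\fh_b$ has right kernel $\fii={\rm Lie}(\bI)$. Indeed, if $Z'$ is in the right kernel then $[\xi,Z']\in\fp\cap\fp_b=\fa$. Since $\ad\xi$ is semisimple, this gives $[\xi,Z']=0$. So there is a constant $C_1$ such that, for $Z'\in\fh_b$,
\begin{equation}\label{dual}
\lambda([Z,Z'])=1\text{ for all }Z\in\fh\cap\Lambda_{2n-C_1}\quad\Longrightarrow\quad Z'\in\fii+\Lambda_{3n}.
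\end{equation}
Let $U=H\cap K_{2n-C_1}$, with Haar measure of volume one. With $f$ as in Lemma \ref{tau}, put
$$v(y)=\int_Uf(u*y)\,du.$$
Then $v\in\tau$. Conjugation by $U$ preserves the restriction of $\phi$ to $K_{3n+C}$, so $v\in V_{3n+C}\subset V_{4n}$. By Lemma \ref{support}, $v$ is supported in $K_{2n-C}*A$.

Suppose $v(he^Z*1)\ne0$. Then $he^Z*1\in K_{2n-C}*a$ for some $a\in A$. The image of $a$ in $\bG/\bG_{\rm der}$ is bounded, so $a$ lies in a fixed compact set. The properties of \eqref{cover} now show that $h\in U'wI$, where $U'=H_b\cap K_{2n-C}$ and $w$ lies in a fixed finite set of representatives for $N_{H_b}(\bA)/I$. For $h\in U'w$ and every $Z\in\fa\cap\Lambda_{4n}$, we have $\Ad(h)Z=\Ad(w)Z+O(6n)$, and therefore
$$v(he^Z*1)=\lambda(\Ad(w)Z)\,v(h*1).$$
If $w\notin I$ then $\Ad(w)^{-1}\xi-\xi$ is a nonzero element of $\fa$, and the integral over $Z$ vanishes. It follows that $\ell(v)$ is a positive multiple of
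$$\int_{U'}\int_Uf(uh*1)\,du\,dh.$$

Since $u*1=1$, we have $uh*1=(uhu^{-1}h^{-1})h*1$. The commutator lies in $K_{3n}$, and its logarithm is $[\log u,\log h]+O(6n)$. The last integral therefore equals
$$\int_{U'}f(h*1)\left(\int_U\lambda([\log u,\log h])\,du\right)dh.$$
The inner integral is $0$ or $1$, and it is $1$ for $h$ near the identity. When it is $1$, implication \eqref{dual} gives $h=ki$, with $i\in I$ and $k\in H_b\cap K_{3n}$. Then $f(h*1)=\phi(k)f(1)=f(1)$. So $\ell(v)$ is a positive multiple of $f(1)$, and it is nonzero.

By Frobenius reciprocity, $\ell$ gives a $G$-map $j:\tau\to C^\infty(G*b)\subset C^\infty(X)$ with $j(v)(b)=\ell(v)$. Equivariance implies $j(v)\in V_{4n}$, so $j(\tau)\subset W$. The component of $j(v)$ in $V^c$ is nonzero, because $j(v)(b)\ne0$. Compose $j$ with the projection $W\to W^c$ provided by Lemma \ref{orth}.
\end{proof}

\subsection{The lower bound}

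We now drop the assumption on $\bA_0$. Let $\bP$ be a parabolic $F$-subgroup opposite to $\theta(\bP)$, and put $\bL=\bP\cap\theta(\bP)$. Let $\Psi$ be the identity component of the group of unramified characters $\chi$ of $L$ with $\chi\circ\theta=\chi^{-1}$. As $\Omega'$ runs through the $L$-orbits in $s(\bL)(F)$, the sets $P*\Omega'$ are open $P$-orbits in $X$. They are distinct, by uniqueness of the factorization in the big cell $P\theta(P)$. Blanc and Delorme proved that, for generic $\chi$, the invariant forms attached to the open orbits extend to the whole induced representation. In our notation this gives:

\begin{fact}[{\cite[Th\'eor\`eme 2.8]{BD}, with \cite[Th\'eor\`eme 4]{La}}]\label{BD}
Let $\tau$ be an irreducible representation of $L$. For $\chi$ outside a proper Zariski closed subset of $\Psi$, and for every $G$-orbit $\Omega\subset X$,
$$\langle\Omega,\Ind_P^G(\tau\chi)\rangle_G\ \ge\ \sum_{\Omega'\subset\Omega}\langle\Omega',\tau\rangle_L .$$
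Here the induction is normalized.
\end{fact}

\begin{theorem}\label{lower}
For every maximal $\theta$-split torus $\bA$ defined over $F$, there is an irreducible unitary representation $\pi$ of $G$ such that
$$\langle\Omega,\pi\rangle_G\ \ge\ \#\big((A\cap\Omega)/s(M)\big)$$
for all $G$-orbits $\Omega\subset X$.
\end{theorem}

\begin{proof}
A generic cocharacter of $\bA_0$ defines a parabolic subgroup $\bP$ as above, with $\bL=Z_\bG(\bA_0)\supset\bM$. The hypothesis of \S\ref{sec:freq} holds for $\bL$. Lemma \ref{orth} and Proposition \ref{transfer} give an irreducible unitary representation $\tau$ of $L$ with
$$\langle\Omega',\tau\rangle_L\ge\#\big((A\cap\Omega')/s(M)\big)$$
for all $\Omega'$. It remains to find a unitary $\chi$ for which Fact \ref{BD} applies and $\Ind_P^G(\tau\chi)$ is irreducible.

The unitary characters are Zariski dense in $\Psi$, so Fact \ref{BD} applies to one of them, say $\chi_1$. It then applies to $\chi=\chi_1\delta_P^{it}$ for all small real $t$. Let $Z_L$ be the split center of $L$. By the geometric lemma, the Jacquet module of $\Ind_P^G(\tau\chi)$ along $P$ has one subquotient $\tau\chi$, and further subquotients indexed by Weyl elements $w\notin W_L$. On the latter, the exponents of $Z_L$ have the form $\omega\cdot({}^w\delta_P)^{it}$, with $\omega$ in a finite set independent of $t$.

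The characters ${}^w\delta_P$ and $\delta_P$ differ on $Z_L$. Otherwise $\rho_P$ would be an orthogonal projection of $w\rho_P$, so that $w\rho_P=\rho_P$ and $w\in W_L$. Thus, for all but countably many $t$, none of these exponents is the central character of $\tau\chi$. By Frobenius reciprocity, $\Ind_P^G(\tau\chi)$ then has only scalar endomorphisms. Being unitary, it is irreducible.
\end{proof}

\section{Stable Symmetric Pairs}

\subsection{Stability in terms of tori}

Let $x\in X$ be semisimple and let $\bL=Z_\bG(x)^\circ$. By Fact \ref{structure}, some maximal $\theta$-split torus of $\bG$ contains $x$. It lies in $\bL$, and $x$ is central in $\bL$. By conjugacy, \emph{every} maximal $\theta$-split torus $\bA$ of $\bL$ contains $x$ and is maximal in $\bG$. Its centralizer $\bM$ then lies in $\bL$.

The next lemma is a variant of a criterion in \cite[\S4]{C}.

\begin{lemma}\label{tori}
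Conditions {\rm(4)} and {\rm(5)} are equivalent.
\end{lemma}

\begin{proof}
The double coset $HgH$ is closed exactly when $x=s(g)$ is semisimple \cite[\S4.2]{C}. Since $s(\sigma(g))=g^{-1}xg$, it is preserved by $\sigma$ exactly when $g^{-1}xg$ is $H$-conjugate to $x$. This means that some element of $gH$ commutes with $x$, that is, $x\in s(Z_G(x))$.

Every semisimple $x\in X$ lies in some $A$, so (5) implies (4). Conversely, $A\cap s(G)$ is a union of cosets of $s(M)$. Each coset contains a regular element $x$, and (4) gives $x\in s(M)$.
\end{proof}

\subsection{Some unstable pairs}

The simply connected cover of $\bG_{\rm der}$ is a product of $\theta$-stable groups $\Res_{F'/F}\bS$. Here $\theta$ is defined over $F'$, and $\bS$ is either absolutely almost simple or, over $\overline F$, a product of two almost simple groups interchanged by $\theta$. We call the groups $\bS$ on which $\theta\ne1$ the \emph{simple factors} of the pair. The \emph{type} of a factor is its Cartan type over $\overline F$. We write ${\rm BDI}(a,b)$ for $(\mathfrak{so}_{a+b},\mathfrak{so}_a\oplus\mathfrak{so}_b)$, with $a\le b$.

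Let $\bA'$ be a maximal $\theta$-split torus of $\bS$ defined over $F'$. Let $\beta$ be a root of $\bA'$ of multiplicity one that is defined over $F'$. The root groups of $\pm\beta$ generate a $\theta$-stable subgroup $\bS_\beta\cong\SL_2$. Its fixed group $\bS_\beta^\theta$ is the norm-one torus of a quadratic \'etale $F'$-algebra $E_\beta$.

\begin{lemma}\label{test}
Let $\chi$ be an algebraic character of $Z_\bS(\bA')$ with $\chi\circ\theta=\chi^{-1}$ and $\langle\chi,\beta^\vee\rangle=1$. Assume that $\chi$ is trivial on the center of $\bS$, or that $\bG=\bS$. If $\chi$ is defined over $F'$, or over $F'(\sqrt d)$ with $d\notin N(E_\beta^\times)$, then $(G,H)$ is not stable.
\end{lemma}

\begin{proof}
The group $N(E_\beta^\times)$ has index at most two in $F'^\times$, so it contains a nonsquare $t$. By hypothesis, $t$ remains a nonsquare in the field of definition of $\chi$. We have $\beta^\vee(t)=s(\beta^\vee(\sqrt t))$. So the obstruction to $\beta^\vee(t)\in s(\bS_\beta(F'))$ is the class of $t$ in $H^1(F',\bS_\beta^\theta)=F'^\times/N(E_\beta^\times)$, which is trivial.

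Choose $\bA\subset\bG$ containing the image of $\Res_{F'/F}\bA'$. The image of $\beta^\vee(t)$ then lies in $A\cap s(G)$. If it were $s(m)$ with $m\in M$, we would have $t=\chi(m)^2$. (When $\bG\ne\bS$, evaluate $\chi$ on the image of $m$ in $\bS_{\rm ad}(F')$.) So (5) fails.
\end{proof}

\begin{proposition}\label{unstable}
The pair $(G,H)$ is not stable if it has a simple factor of one of these types:
\begin{itemize}
\item[(a)] {\rm G, FI, EI, EII, EV, EVI, EVIII, EIX};
\item[(b)] ${\rm BDI}(a,b)$ with $3\le a\le b-3$, or with $a=2$ and $b\ge5$ odd.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $\beta$ be the highest root and let $\alpha$ be the simple root with $\langle\alpha,\beta^\vee\rangle=1$. Then $\alpha$ is an end node of the Dynkin diagram. In every exceptional Tits index over a $p$-adic field, $\alpha$ and its neighbor are distinguished and Galois-fixed \cite{T}. Deleting these two nodes thus defines a flag variety whose $F'$-points are Zariski dense.

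In the Satake diagrams of the listed types, both nodes are white and carry no arrow. So a generic point $\bP$ of this variety is opposite to $\theta(\bP)$, and the connected center of $\bL=\bP\cap\theta(\bP)$ is $\theta$-split. Take such a $\bP$ over $F'$, and take $\bA'\subset\bL$. The roots $\alpha$ and $\beta$ are orthogonal to the roots of $\bL$. Hence they are $F'$-rational characters of $\bL$, inverted by $\theta$, and they have multiplicity one as roots of $\bA'$. Apply Lemma \ref{test} with $\chi=\alpha$.

(b) Here $\bS$ is the spin group of a space $V$ that is either quadratic over $F'$ or skew-hermitian over the quaternion division algebra $D$. Since $a\ne b$, the involution comes from an orthogonal decomposition $V=V_1\oplus V_2$ over $F'$. Let $\pm e_1,\dots,\pm e_a$ be the nonzero weights of $\bA'$ in the standard representation. The roots $\pm e_i\pm e_j$ have multiplicity one. We take $\beta=e_1+e_2$. We take $\chi=e_1-e_3$ if $a\ge3$, and $\chi=e_1$ if $a=2$. In both cases $\chi$ is trivial on the center. It remains to choose $\bA'$.

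Suppose $V$ is quadratic, with $V_1=\langle q_1,\dots,q_a\rangle$. Forms in at least four variables represent every nonzero scalar, so $V_2$ contains $\langle-q_1,\dots,-q_k\rangle$ for $k=\min(a,3)$. Choose $\bA'$ to contain the split tori of the $k$ hyperbolic planes $\langle q_i,-q_i\rangle$. Then $\beta$ and $\chi$ are defined over $F'$.

Suppose $V$ is skew-hermitian. Then $V_1=\langle\delta_1,\delta_2,\dots\rangle$ has rank at least two, with $\delta_i$ pure quaternions, and $V_2$ has rank at least four. Skew-hermitian forms of rank at least four are isotropic \cite[Chapter 10]{Sch}, so $V_2$ contains $\langle-\delta_1,-\delta_2\rangle$. Choose $d\in F'^\times$ whose Hilbert symbols with $\delta_1^2$ and $\delta_2^2$ are both $-1$. There are elements $j_i\in D$ with $j_i^2=d$ and $j_i\delta_i=-\delta_ij_i$.

The plane $\langle\delta_i,-\delta_i\rangle$ has the isotropic lines spanned by $(1,\pm1)$. Their common stabilizer is $D^\times$, on which $\theta(x)=\delta_i^{-1}\bar x^{-1}\delta_i$. So $F'(j_i)^\times$ is $\theta$-split. Choose $\bA'$ to contain these two tori, with weights $e_1,e_2$ on the first and $e_3,e_4$ on the second. Then $\beta$ is defined over $F'$, and $\chi$ is defined over $F'(\sqrt d)$. The torus $\bS_\beta^\theta$ maps into the product of the unitary groups of $\langle\delta_1\rangle$ and $\langle-\delta_1\rangle$. Therefore $E_\beta=F'(\delta_1)$, and $d\notin N(E_\beta^\times)$.
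\end{proof}

\subsection{The remaining types}

A type is \emph{quasi-split} if $\bM$ is a torus. This includes the case in which $\theta$ interchanges two factors.

\begin{definition}
Let $\mathscr L$ consist of the quasi-split types, together with AII, AIII, EIII, EIV, EVII, FII, the types ${\rm BDI}(1,b)$ with $b\ge5$, and the types ${\rm BDI}(2,b)$ with $b\ge8$ even.
\end{definition}

The type ${\rm BDI}(1,4)$ belongs to CII, and ${\rm BDI}(2,6)$ belongs to DIII. So Cartan's list and Proposition \ref{unstable} show that a stable pair with no factor of type CII or DIII has all its factors in $\mathscr L$.

\begin{lemma}\label{closure}
If all simple factors of $\bG$ lie in $\mathscr L$, then the same holds for $Z_\bG(x)^\circ$, for every $x$ in $A$ or $\fa$.
\end{lemma}

\begin{proof}
Centralizers in a quasi-split factor are quasi-split. Centralizers in a factor of type A have factors of type A, and all their involutions lie in $\mathscr L$.

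For the other types, note that the roots of $\bA$ in $Z_\bG(x)$ form a closed subsystem of the restricted root system, with the same multiplicities. An irreducible restricted root system with its multiplicities determines the type. The table lists multiplicities from short roots to long roots. Its last column gives the types of the proper irreducible closed subsystems, apart from the quasi-split type $(\mathfrak{sl}_2,\mathfrak{so}_2)$.
$$\begin{array}{l|l|l}
{\rm BDI}(1,b)&A_1\ (b-1)&\text{none}\\
{\rm BDI}(2,b)&B_2\ (b-2,1)&{\rm BDI}(1,b-1)\\
{\rm FII}&BC_1\ (8,7)&{\rm BDI}(1,8)\\
{\rm EIV}&A_2\ (8)&{\rm BDI}(1,9)\\
{\rm EIII}&BC_2\ (8,6,1)&{\rm BDI}(2,8),\ {\rm BDI}(1,7),\ {\rm AIII}\\
{\rm EVII}&C_3\ (8,1)&{\rm BDI}(2,10),\ {\rm BDI}(1,9),\ {\rm EIV}
\end{array}$$
All of these lie in $\mathscr L$.
\end{proof}

\subsection{Distributions on the nilpotent cone}

In this subsection $\bS$ is a simple factor, $\fh\oplus\fp$ is its Lie algebra over $F'$, and $H_0=\bS^\theta(F')$. The nilpotent cone $\mathscr N\subset\fp$ consists of finitely many $H_0$-orbits. Fourier transforms are defined using the Killing form.

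\begin{definition}
The factor $\bS$ is {\bf special} if there is no nonzero $H_0$-invariant distribution on $\fp$ that is supported in $\mathscr N$ together with its Fourier transform.

It is {\bf odd} if it has a maximal $\theta$-split torus $\bA'$ over $F'$ with the following property: each $\theta$-fixed element of $\bS_{\rm ad}(F')$ that centralizes $\bA'$ has an odd power that preserves every $H_0$-orbit in $\mathscr N$.
\end{definition}

\begin{proposition}\label{dichotomy}
Every simple factor whose type lies in $\mathscr L$ is special or odd.
\end{proposition}

\noindent This is the combination of Lemmas \ref{special} and \ref{odd} below.

\subsubsection{Special factors}

For $e\in\mathscr N$, choose an $\mathfrak{sl}_2$-triple $(e,h,e')$ with $h\in\fh$ and $e'\in\fp$, taking $h=0$ if $e=0$. Let $\nu(e)$ be the trace of $\ad h$ on the centralizer $\fh^e$. If subscripts denote weights of $h$, then $\mathfrak{sl}_2$-theory gives
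\begin{equation}\label{nu}
\nu(e)=\sum_{j>0}j\,(\dim\fh_j-\dim\fp_{j+2}).
\end{equation}
The element $e$ is \emph{distinguished} if its centralizer $\fp^e$ lies in $\mathscr N$.

\begin{fact}\label{homog}
Suppose a distribution $T$ on $\fp$ and its Fourier transform are supported in $\mathscr N$. Then $T$ is homogeneous of degree $\frac12\dim\fp$, up to a unitary character, where Haar measure has degree $\dim\fp$ \cite[\S5]{AG}. Moreover, the distinguished elements are dense in the support of $T$ \cite[Corollary 4.3.5]{A}.
\end{fact}

\begin{fact}[{\cite{Se,LS}; see \cite[\S5.2]{A}}]\label{nice}
For a quasi-split type other than $(\mathfrak{sl}_{2a+1},\mathfrak s(\mathfrak{gl}_a\oplus\mathfrak{gl}_{a+1}))$, every distinguished $e$ satisfies $\nu(e)<\dim\fp$.
\end{fact}

\begin{lemma}\label{special}
The types in Fact \ref{nice} are special. So are {\rm AII}, {\rm EVII}, ${\rm BDI}(1,b)$ with $b\ge5$, and ${\rm BDI}(2,b)$ with $b\ge8$.
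\end{lemma}

\begin{proof}
Let $T\ne0$ be an invariant distribution as in Fact \ref{homog}. Some orbit $\Ad(H_0)e$ is open in its support, and $e$ is then distinguished. On this orbit $T$ is an invariant measure. The cocharacter with differential $h$ sends $e$ to $t^2e$, so dilation by $t^2$ scales this measure by $|t|^{\nu(e)}$. Hence $\nu(e)=\dim\fp$. We show that this is impossible in each case. Fact \ref{nice} settles the first one.

{\it Type {\rm AII}.} Here $e$ is a self-adjoint operator on a symplectic space of dimension $2a\ge4$. The space is an orthogonal sum of $e$-stable subspaces, each consisting of two Jordan blocks of equal size. If there were several summands, a traceless combination of the projections would be a nonzero semisimple element of $\fp^e$. So there is only one. Then $\fh^e$ has the weights $0,2,\dots,2a-2$, each three times, and $\nu(e)=3a(a-1)$. This differs from $\dim\fp=(2a+1)(a-1)$.

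{\it Type {\rm BDI}.} The standard representation $V_1\oplus V_2$ is a sum of $\mathfrak{sl}_2$-strings whose members lie alternately in $V_1$ and $V_2$. The weights on each $V_i$ are symmetric about $0$. For $a=1$, the nonzero weights are $\pm2$ on $V_2$, or there are none. So $\nu(e)$ is $2b-4$ or $0$, while $\dim\fp=b$. For $a=2$, the possible nonzero weights and the values of \eqref{nu} are:
$$\begin{array}{c|cccccc}
V_1&\text{none}&\pm2&\pm1&\text{none}&\text{none}&\pm2\\
V_2&\text{none}&\text{none}&\pm1&\pm2&\pm2,\pm2&\pm4\\ \hline
\nu(e)&0&0&b-2&2b-4&4b-12&4b-12
\end{array}$$
Since $b\ne6$, none of these values is $\dim\fp=2b$.

{\it Type {\rm EVII}.} Over $\overline F$, write
$$\mathfrak e_7=\mathfrak{sl}(V)\oplus\mathfrak{sl}_3\oplus(\Lambda^2V\otimes\overline F^3)\oplus(\Lambda^2V\otimes\overline F^3)^*,$$
where $V=V_1\oplus V_2$ and $\dim V_i=3$. The element of $\SL(V)$ that acts by $\sqrt{-1}$ on $V_1$ and by $-\sqrt{-1}$ on $V_2$ gives an involution with $\dim\fp=54$. We may take it to be $\theta$.

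Each decomposition of $V$ into alternating strings gives an element $e\in\mathscr N$. Let $x_i$ and $y_i$ be the weights of $h$ on $V_1$ and $V_2$. Apart from some zeros, the weights on $\fh$ are $\pm(x_i-x_j)$ and $\pm(y_i-y_j)$ for $i<j$, and three copies of each $\pm(x_i+y_j)$. The weights on $\fp$ are all the $\pm(x_i-y_j)$, and three copies of $\pm(x_i+x_j)$ and $\pm(y_i+y_j)$ for $i<j$. Put $\kappa=\sum x_i$. Formula \eqref{nu} gives:
$$\begin{array}{c|c|c|c}
(x_i)&(y_i)&\kappa&\nu(e)\\ \hline
1,0,0&-1,0,0&1&16\\
1,1,0&-1,-1,0&2&16\\
1,-1,0&1,-1,0&0&32\\
1,1,1&-1,-1,-1&3&0\\
1,1,-1&-1,-1,1&1&32\\
2,-2,0&0,0,0&0&44\\
2,-2,1&0,0,-1&1&48\\
2,-2,0&2,-2,0&0&60\\
3,-1,0&1,-3,0&2&52\\
3,-1,1&1,-3,-1&3&44\\
3,-1,-1&1,-3,1&1&60\\
4,0,-4&2,-2,0&0&84\\
5,1,-3&3,-1,-5&3&84
\end{array}$$
Interchanging $V_1$ and $V_2$ preserves $\nu$ and changes the sign of $\kappa$. So we obtain $22$ distinct pairs $(\kappa,\nu)$. Both numbers depend only on the $\bS^\theta$-orbit of $e$, since $\kappa$ measures the component of $h$ in the center of $\fh$. There are exactly $22$ nonzero nilpotent orbits in type EVII \cite{D}, so we have found all of them. The value $54$ does not occur.
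\end{proof}

\subsubsection{Odd factors}

\begin{lemma}\label{odd}
The types {\rm EIII}, {\rm EIV} and {\rm FII} are odd. So is the type $(\mathfrak{sl}_{a+b},\mathfrak s(\mathfrak{gl}_a\oplus\mathfrak{gl}_b))$ with $a<b$.
\end{lemma}

\begin{proof}
In the first three cases the center of $\bS$ is killed by $3$. If $m\in\bS_{\rm ad}(F')$ is $\theta$-fixed, then $m^3$ lifts to some $g\in\bS(F')$, and $s(g)$ is central. Hence $m^9$ lifts to $g^3\in H_0$.

In the last case, $\bS$ is the derived group of a group $\tilde\bS$. This is either the general linear group of a space $V$ over a division algebra, or the unitary group of a hermitian space $V$ over a quadratic extension $E$. Since $a\ne b$, the involution comes from a rational decomposition $V=V_1\oplus V_2$. Put $\tilde H=\tilde\bS^\theta(F')$. Then $H_0$ is the kernel of the determinant (or reduced norm) $\tilde H\to\Delta$, where $\Delta$ is $F'^\times$ or the norm-one group of $E$.

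Given $e\in\mathscr N$, decompose $V=\bigoplus V_{k,i}\otimes S_k$. Here $S_k$ is the $k$-dimensional irreducible $\mathfrak{sl}_2$-module, and $V_{k,i}$ is the space of its highest weight vectors in $V_i$. Since $a\ne b$, some $V_{k,i}$ with $k$ odd is nonzero. In the unitary case it carries a nondegenerate hermitian form. The general linear or unitary group of $V_{k,i}$ lies in $\tilde H$ and fixes $e$, and its image in $\Delta$ is $\Delta^k$. So the $k$-th power of any element of $\tilde H$ preserves $\Ad(H_0)e$. The product of the odd integers up to $a+b$ is thus an exponent that works for all $e$.

In the linear case, Hilbert's Theorem 90 shows that every $\theta$-fixed element of $\bS_{\rm ad}(F')$ comes from $\tilde H$, and we are done.

In the unitary case, take orthogonal bases $(u_i)$ of $V_1$ and $(v_i)$ of $V_2$. Let $\bA'$ be the product of one-dimensional $\theta$-split tori in the special unitary groups of the planes $Eu_i\oplus Ev_i$, for $i\le a$. A $\theta$-fixed element of $\bS_{\rm ad}(F')$ that centralizes $\bA'$ is represented by a similitude preserving $V_1$ and the first plane. It therefore preserves $Eu_1$, so its multiplier is a norm from $E$. After scaling, it lies in $\tilde H$.
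\end{proof}

\subsection{Descent}

We return to the notation for $\bG$.

\begin{fact}[{\cite[Theorem 3.1.1]{AG}}]\label{descent}
Let a reductive $F$-group $\bR$, possibly disconnected, act on a smooth affine variety $\bY$, and let $\epsilon$ be a character of $R$. Suppose that, for each $y\in Y$ with closed orbit, the normal space to the orbit at $y$ carries no nonzero $(R_y,\epsilon)$-equivariant distribution. Then $Y$ carries no nonzero $(R,\epsilon)$-equivariant distribution.
\end{fact}

\begin{proposition}\label{linear}
Assume that all simple factors of $\bG$ lie in $\mathscr L$. Let $g\in G$ be such that $z=s(g)$ is central. Suppose $z\in s(M)$ for every maximal $\theta$-split torus $\bA$ defined over $F$. Then every $H$-invariant distribution $T$ on $\fp$ with $\Ad(g)T=-T$ is zero.
\end{proposition}

\begin{proof}
We use induction on $\dim\bG$. The statement depends only on the coset $gH$, so for any given $\bA$ we may assume $g\in M$.

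The element $g$ normalizes $\bH$, and $z^{-1}g^2\in H$. Form the group $\bR=\bH\sqcup\tilde g\bH$, where $\tilde g$ acts on $\bH$ and $\fp$ as $g$ does, and $\tilde g^2=z^{-1}g^2$. Let $\epsilon$ be the nontrivial character of $R/H$.

Write $\fp=\fz\oplus\bigoplus_i\fp^{(i)}$, where $\fz$ is central and the $\fp^{(i)}$ come from the simple factors. Let $\mathscr N$ be the product of their nilpotent cones. We first show that $T$ is supported in $\fz\times\mathscr N$.

The complement of this set is covered by $\bR$-stable affine open sets. A point $x$ with closed orbit in one of them is semisimple and noncentral. Put $\bL=Z_\bG(x)$. The normal space at $x$ is $\fp\cap\fl$. Every maximal $\theta$-split torus of $\bL$ is maximal in $\bG$, and its centralizer lies in $\bL$. So we may assume $g\in L$, and by Lemma \ref{closure} the hypotheses hold for $\bL$. The induction hypothesis and Fact \ref{descent} prove the assertion about the support.

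Suppose the $i$-th factor is special. The partial Fourier transform of $T$ along $\fp^{(i)}$ has the same equivariance as $T$, so it too is supported in $\fz\times\mathscr N$. Pairing with test functions in the other variables gives $T=0$.

Otherwise all factors are odd, by Proposition \ref{dichotomy}. Choose $\bA$ to contain the images of the tori in the definition of oddness, and take $g\in M$. Some odd power $g^k$ then preserves every $H$-orbit in $\mathscr N$. It acts trivially on $\fz$ and sends $T$ to $-T$. If $T\ne0$, pair it with a suitable test function on $\fz$ and restrict the result to an orbit that is open in its support. We get a nonzero multiple of a positive measure, which $g^k$ cannot send to its negative.
\end{proof}

\subsection{The main theorem}

Recall conditions (1)--(5) from the introduction.

\begin{theorem}\label{main}
Let $\bG$ be a connected reductive group over a finite extension $F$ of $\mathbb Q_p$, and let $\theta$ be an $F$-involution. Then
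$$(3)\ \Longrightarrow\ (2)\ \Longrightarrow\ (1)\ \Longrightarrow\ (4)\ \Longleftrightarrow\ (5).$$
If no simple factor has type {\rm CII} or {\rm DIII}, then the five conditions are equivalent.
\end{theorem}

\begin{proof}
The Gelfand--Kazhdan criterion \cite[Theorem 2.3.2]{AGS} says that (3) implies (2). For unitary $\pi$, the contragredient is the complex conjugate, so (2) implies (1). Theorem \ref{lower}, with $\Omega=s(G)$, shows that (1) implies (5). Lemma \ref{tori} gives the equivalence of (4) and (5).

Now assume (5), and assume that no factor has type CII or DIII. By Proposition \ref{unstable}, all factors lie in $\mathscr L$. We apply Fact \ref{descent} to the action of $\bR=(\bH\times\bH)\rtimes\langle\sigma\rangle$ on $\bG$, with $\epsilon$ the sign character of $\langle\sigma\rangle$.

Let $g\in G$ have a closed orbit. Then $x=s(g)$ is semisimple. Put $\bL=Z_\bG(x)^\circ$. Every maximal $\theta$-split torus $\bA$ of $\bL$ over $F$ contains $x$, and so $x\in s(M)$ by (5). In particular, after changing $g$ within $gH$, we may assume $g\in L$.

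After right translation by $g^{-1}$, the tangent space to the orbit at $g$ is $\fh+\Ad(g)\fh$. Its orthogonal complement $\fp\cap\fp_x=\fp\cap\fl$ is nondegenerate, and we identify it with the normal space. For $h\in L\cap H$, the element $(h,g^{-1}hg)$ of $H\times H$ fixes $g$ and acts on this space by $\Ad(h)$. For small $Z\in\fp\cap\fl$,
$$\sigma(e^Zg)=xg^{-1}e^Z=e^{\Ad(g)^{-1}Z}g\cdot xg^{-2},$$
and $xg^{-2}\in H$. So the stabilizer of $g$ also contains an element with $\epsilon=-1$ that acts by $\Ad(g)^{-1}$. By Lemma \ref{closure} and Proposition \ref{linear}, applied to $\bL$, the normal space carries no nonzero equivariant distribution. Fact \ref{descent} now gives (3).
\end{proof}

\begin{corollary}\label{exceptional}
Let $\bG$ be absolutely almost simple of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, and let $\theta\ne1$. Then $(G,H)$ is a Gelfand pair if and only if its type is {\rm FII}, {\rm EIII} or {\rm EIV}, or its type is {\rm EVII} and $\bG$ is adjoint.
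\end{corollary}

\begin{proof}
The group $\bI$ is the stabilizer in $\bH$ of a generic point of $\fp$. In each of the four listed cases, $\bH$ has a normal $F$-subgroup $\bH'$ with the following description over $\overline F$:
$$\begin{array}{l|l|l|l}
&\bH'&\fp&\bI\cap\bH'\\ \hline
{\rm FII}&\bH=\Spin_9&16&\Spin_7\\
{\rm EIV}&\bH=F_4&26&\Spin_8\\
{\rm EIII}&\bH_{\rm der}=\Spin_{10}&16\oplus16^*&\Spin_6\\
{\rm EVII}&\bH^\circ&27\oplus27^*&\Spin_8
\end{array}$$
The first two stabilizers are classical. In the third row, a generic spinor has stabilizer $\Spin_7\ltimes\mathbb G_a^8$ \cite{I}. Its unipotent radical acts simply transitively on the generic fibers of a projection $16^*\to1\oplus7$, which leaves $\Spin_6$. In the fourth row, $\bH^\circ$ is the structure group of the Albert algebra. A generic element of $27$ has stabilizer $F_4$, and we are reduced to the second row. In every case $\bH=\bH'\bI$. For EVII this is Fact \ref{structure}(a), and for EIII it holds because $\bH$ is connected and $\dim\bI=16$.

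For $a\in A$, the $\bI$-torsor $\{m\in\bM:s(m)=a\}$ induces the $\bH$-torsor $\{g\in\bG:s(g)=a\}$. If $a\in s(G)$, its class therefore dies in the cohomology of $\bH/\bH'=\bI/(\bI\cap\bH')$. So it comes from $H^1(F,\bI\cap\bH')$, which is trivial by Kneser's theorem for simply connected groups. This proves (5).

By Proposition \ref{unstable}, it remains to show that (5) fails when $\bG$ is simply connected of type EVII. The restricted roots are $\pm e_i\pm e_j$ and $\pm2e_i$, and the latter have multiplicity one. We apply Lemma \ref{test} to $\beta=2e_1$ and the minuscule weight $\chi=e_1+e_2+e_3$. In Bourbaki's numbering, the white nodes are $1,6,7$, and node $7$ gives the root $2e_3$. If $\bG$ is split, the argument of Proposition \ref{unstable}(a) provides a split $\bA$, and we are done.

If $\bG$ is not split, nodes $1$ and $6$ are distinguished and node $7$ is not. The same argument provides $\bA$ for which $e_1$ and $e_2$ are defined over $F$, and the roots $\pm2e_3$ generate $\SL_1(D)$ for the quaternion division algebra $D$. Let $F(\sqrt d)$ be the field of definition of $e_3$. The tori $\SL_1(D)^\theta$ and $\bS_\beta^\theta$ are coroot tori of roots occurring in $\fp$, so both are isogenous to $\bH/\bH_{\rm der}$. Thus $D$ is generated by anticommuting generators of $F(\sqrt d)$ and $E_\beta$. Since $D$ is a division algebra, $d\notin N(E_\beta^\times)$, and Lemma \ref{test} applies.
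\end{proof}

\begin{example}
Let $E/F$ be quadratic, let $\bH$ be connected reductive, and let $\bG=\Res_{E/F}\bH$ with its Galois involution. The groups $\bM$ are the $\Res_{E/F}\bT$, for $\bT$ a maximal $F$-torus of $\bH$. By Theorem \ref{main}, $(\bH(E),\bH(F))$ is a Gelfand pair if and only if
$$H^1(F,\bT)\to H^1(E,\bT)\times H^1(F,\bH)$$
has trivial kernel for every such $\bT$.

For instance, take a quadratic extension $E'\ne E$ and let
$$\bH=\{(g,t)\in\GL_2\times\Res_{E'/F}\mathbb G_m\ :\ \det g=N(t)\}.$$
Then $H^1(F,\bH)$ is trivial. The maximal torus attached to $E'^\times\subset\GL_2(F)$ has $H^1(F,\bT)=F^\times/N(E'^\times)$, and this group dies over $E$. So some irreducible unitary representation has multiplicity at least two. Yet $H$ has only one open orbit on the flag variety $\mathbb P^1(E)$, because $N(E^\times)N(E'^\times)=F^\times$. Thus uniqueness of open orbits does not imply stability even for quasi-split $\bG$, contrary to a conjecture in the introduction of \cite{C}.
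\end{example}

\end{document}
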